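\documentclass[leqno,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\PP}{\mathbb P}\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\HH}{\mathbb H}\newcommand{\EE}{\mathbb E}\newcommand{\VV}{\mathbb V}\newcommand{\MM}{\mathbb M}
\newcommand{\A}{\mathcal A}\newcommand{\Ec}{\mathcal E}\newcommand{\Fc}{\mathcal F}
\newcommand{\Hc}{\mathcal H}\newcommand{\Kc}{\mathcal K}\newcommand{\Lc}{\mathcal L}
\newcommand{\Mc}{\mathcal M}\newcommand{\Nc}{\mathcal N}\newcommand{\Oc}{\mathcal O}
\newcommand{\Sc}{\mathcal S}\newcommand{\Xc}{\mathcal X}\newcommand{\g}{\mathfrak g}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Spec}{Spec}
\theoremstyle{plain}
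\newtheorem{theorem}{\indent\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\indent\sc Lemma}
\newtheorem{corollary}[theorem]{\indent\sc Corollary}
\newtheorem{proposition}[theorem]{\indent\sc Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{\indent\sc Definition}
\newtheorem{example}[theorem]{\indent\sc Example}

\title{On the multiplicity of the exceptional fibres\\ of an abelian scheme}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\sc Abstract.} Let $\A$ be an abelian scheme over a curve, defined over the algebraic numbers. We study the points where the fibre acquires new endomorphisms, and prove that all but finitely many of them have multiplicity one: the endomorphism ring does not deform to first order. Nothing is assumed about the monodromy or the degenerations. For a family of K3 surfaces over a curve, it follows that the Noether--Lefschetz points are reduced, with finitely many exceptions.

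These points do not have bounded height in general. The main step is a height bound which holds at the \emph{multiple} ones, and comes from the negativity of the kernel of the Higgs field. The same principle shows that in a simple non-isotrivial abelian surface scheme the sections meet any given divisor transversally, outside a finite set of fibres which does not depend on the section.

\section{Introduction}

Let $\pi:\A\to B$ be an abelian scheme of relative dimension $g$ over a smooth irreducible curve, both defined over $\Qb$. An endomorphism of a fibre $\A_b$ will be called \emph{generic} if it extends to $\A$ over an \'etale neighbourhood of $b$, and \emph{exceptional} otherwise. We shall be concerned with the set
\begin{equation}\label{E.X}
X_\A=\{b\in B(\Qb)\ :\ \A_b \text{ has an exceptional endomorphism}\}.
\end{equation}
It is the analogue, for pure Shimura varieties, of the set of points where a section of an elliptic scheme takes a torsion value.

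\subsection{Generalities on $X_\A$}

\underline{\it $X_\A$ is often dense}: For a non-isotrivial elliptic scheme it consists of the fibres with complex multiplication. For a product of two elliptic schemes which are not isogenous, it contains the intersections of $B$ with all the modular curves $Y_0(N)$. For abelian surfaces we meet the Humbert surfaces. For the Kuga--Satake scheme of a non-isotrivial family of K3 surfaces, $X_\A$ contains the points where the Picard number jumps, and these are dense for the complex topology \cite{Og}.

\medskip

\underline{\it $X_\A$ need not have bounded height}: Torsion values have bounded height by Silverman's theorem \cite{Si}, whereas singular moduli do not. Habegger \cite{Hb} conjectured that the points where a non-special plane curve meets $Y_0(N)$ have height $\ll\log N$, and proved such a bound when the two coordinates have different degrees. The lack of bounds of this kind is the well-known difficulty in the Zilber--Pink conjecture for Shimura varieties; see for instance \cite{Pa}.

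\subsection{Our issues}

\subsubsection{Multiplicities}
An exceptional endomorphism $\lambda$ of $\A_b$ extends to some infinitesimal neighbourhood of $b$ in $B$. The greatest length $m_\lambda(b)$ of such a neighbourhood is its \emph{multiplicity}. We let $m(b)$ be the least of these numbers, that is, the length of the Hodge locus on which all of $\End(\A_b)$ persists.

For torsion values, Corvaja, Demeio, Masser and Zannier \cite{CDMZ}, and independently Ulmer and Urz\'ua \cite{UU}, proved that the multiplicity is $1$ with finitely many exceptions. Our main result, Theorem \ref{T.main}, is the corresponding statement for $X_\A$:

\medskip
\centerline{\it for every $\A\to B$, we have $m(b)=1$ for all but finitely many $b\in X_\A$.}
\medskip

\noindent The application to K3 surfaces is Corollary \ref{C.K3}.

Tangencies with algebraic subgroups have also been treated by March\'e and Maurin \cite{MM} for two-dimensional tori, by Ottolini \cite{Ot} for abelian schemes, and by Ballini, Capuano and Ottolini \cite{BCO} for split semiabelian varieties. In the modular setting there are related results of Spence \cite{Sp}, Aslanyan \cite{As} and Ballini; see the introduction of \cite{BCO}. We know of no earlier theorem for arbitrary abelian schemes, or for K3 surfaces.

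\subsubsection{Heights at multiple points}
With bounded height unavailable, we extract a height bound from the multiplicity itself. Theorem \ref{T.height} says that
\[
m_\lambda(b)\ge2\quad\Longrightarrow\quad h(b)\ll\log(2\|\lambda\|),
\]
where $\|\lambda\|$ is the Rosati norm. So a bound of Habegger's type always holds at the points of tangency. The reason is that $\lambda$ is then an integral vector, of size $\|\lambda\|$, in the kernel of the Higgs field, and this kernel is a negative vector bundle apart from a unitary piece.

The negativity goes back to Griffiths; for the form used here see Zuo \cite{Zu}. The idea of combining a logarithmic height bound with the estimates of Masser and W\"ustholz, within the strategy of Pila and Zannier \cite{PZ}, is that of Habegger and Pila \cite{HP1}. In a constant group, a height bound is deduced from tangency in \cite{BCO} by means of the Gauss map.

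\subsubsection{Targets other than torsion}
In Section \ref{S.curve} we return to sections, and replace the torsion divisors of \cite{CDMZ} by an arbitrary family $V$ of curves in a simple non-isotrivial abelian scheme with $g\ge2$. Theorem \ref{T.curve} says that, outside finitely many fibres, no section is tangent to $V$ without being contained in it. For $g=2$ this covers every divisor. Here the height bound comes from the ampleness of a cotangent bundle, as in Grauert's proof \cite{Gr} of the Mordell conjecture over function fields.

\subsubsection{What remains open}
Theorem \ref{T.main} says that \emph{some} exceptional endomorphism has multiplicity $1$. When the exceptional classes under consideration have rank one modulo the generic ones, they all do. At points of higher rank we do not exclude that some combination with very large coefficients is multiple (Theorem \ref{T.small} says how large). For a Hodge generic curve in an orthogonal Shimura variety of dimension at least $2$, the Zilber--Pink conjecture predicts that there are only finitely many such points; the proof in \cite{BCO} relies in the same way on Zilber--Pink for curves. Also, we work only over $\Qb$.

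\section{The Higgs field}\label{S.Higgs}

Let $k\subset\Qb\subset\C$ be a number field of definition and $\bar B$ the smooth completion of $B$. Let $h\ge0$ be a Weil height on $\bar B$ for an ample divisor $D$, and put $d(b)=[k(b):k]$. Sums $\sum_v$ run over the places of a suitable number field, with the weights used for the absolute height. The letters $c,\kappa$, which may change from line to line, and all implied constants depend only on the fixed data.

Our statements are not affected if we enlarge $k$, remove finitely many points of $B$, pass to a finite cover, or replace $\A$ by an isogenous scheme. We shall therefore assume the following.
\begin{itemize}
\item $B$ is affine, and $\A$ has a principal polarization and a level $3$ structure.
\item The Zariski closure $G$ of the monodromy group of $\HH=(H_1(\A_b,\Z))_b$ is connected.
\item $\A$ extends to a semiabelian scheme $\mathfrak G$ over a proper flat model $\mathfrak B$ of $\bar B$ over the integers of $k$. This is Gabber's lemma \cite{De2}.
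\end{itemize}

Let $\Hc$ be the de Rham homology bundle, with its connection and its Hodge subbundle $F$. Thus $\Hc/F=\Lie\A$, and the polarization identifies $F$ with the dual of $\Lie\A$. The local system $\EE=\End(\HH)$ is a variation of Hodge structure of weight $0$, with de Rham bundle $\Ec=\End(\Hc)$, and
\[
\End(\A_b)=\EE_b\cap F^0\Ec_b .
\]
It is polarized by the flat form $\Tr(xy^\dagger)$, where $\dagger$ is the adjoint for the Riemann form. On real vectors of type $(0,0)$ this form is positive definite and gives the Hodge norm. In particular the Rosati norm $\|\lambda\|=\Tr(\lambda\lambda^\dagger)^{1/2}$ of an endomorphism is its Hodge norm at every complex embedding, and $\|\lambda\|\ge1$ if $\lambda\ne0$.

The connection induces an $\Oc_B$-linear map, the \emph{Higgs field}
\[
\theta:F^0\Ec\longrightarrow(\Ec/F^0\Ec)\otimes\Omega_B .
\]
It is defined over $k$ and factors through $\Ec^0=F^0\Ec/F^1\Ec=\End(\Lie\A)\oplus\End(F)$. We extend $\Ec^0$ to $\bar B$, and to $\mathfrak B$, by means of $\Lie\mathfrak G$ and its dual.

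We recall the behaviour near a point of $\bar B\setminus B$, with local parameter $z\in k(B)$ (see \cite{FC}, \cite{Sc}). On a sector, the period matrix in a suitable symplectic basis is
\begin{equation}\label{E.tau}
\tau(z)=\frac{\log z}{2\pi i}\,N+\tau_0(z),
\end{equation}
with $N$ constant and $\tau_0$ holomorphic at $0$. The eigenvalues of $\operatorname{Im}\tau$ lie between $c^{-1}$ and $c\log(1/|z|)$, and $\Lie\mathfrak G$ has a frame with Gram matrix $(\operatorname{Im}\tau)^{-1}$. Consequently:

\medskip
\noindent{\bf(L)} \emph{The Hodge metric on $\Ec^0$ agrees with a continuous metric on $\bar B$ up to a factor $c\,(\log 1/|z|)^c$. On a sector, the same holds for the Hodge metric on $\EE$ and a metric which is constant in a flat frame.}
\medskip

A vector of $\EE_b\otimes\C$ will be called \emph{bounded} if its monodromy orbit is bounded. Such vectors form a linear subspace.

\begin{lemma}\label{L.bounded}
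{\rm(a)} A bounded endomorphism of $\A_b$ is generic.

{\rm(b)} If $M\in\EE_b\otimes\R$ and $G\cdot M\subset F^0\Ec_b$, then $M$ is bounded.
\end{lemma}
\begin{proof}
(a) The orbit is a bounded subset of a lattice, hence finite. Since $G$ is connected, the endomorphism is invariant. By the theorem of the fixed part it has type $(0,0)$ everywhere, and so it comes from an endomorphism of $\A$ \cite[\S\S4.1, 4.4]{De1}.

(b) The monodromy orbit consists of real vectors in $F^0$, which are of type $(0,0)$. The flat form is constant on the orbit and positive definite on the space of such vectors.
\end{proof}

\subsection{Multiplicity}

\begin{definition}
Let $\lambda\in\End(\A_b)$ be exceptional. We let $m_\lambda(b)$ be the largest $m$ such that $\lambda$ extends to the restriction of $\A$ to $\Spec(\Oc_{B,b}/\mathfrak m_b^m)$. We call $\lambda$ \emph{multiple} if $m_\lambda(b)\ge2$. For $b\in X_\A$ we put $m(b)=\min_\lambda m_\lambda(b)$.
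\end{definition}

This notion is algebraic, so it is invariant under Galois conjugation over $k$. The next lemma gives an analytic description.

\begin{lemma}\label{L.mult}
The number $m_\lambda(b)$ is finite, and equals the order of vanishing at $b$ of the image in $\Ec/F^0\Ec$ of the flat section through $\lambda$. In particular, $\lambda$ is multiple if and only if $\theta_b(\lambda)=0$.
\end{lemma}
\begin{proof}
An extension is unique if it exists, so we may work over $\C$. Put $R=\Oc_{B,b}/\mathfrak m_b^m$. Analytically, $\A_R$ is the quotient of $(\HH_b\otimes R)/F$ by $\HH_b$. By GAGA, its endomorphisms are the endomorphisms of $\HH_b$ which preserve $F\subset\HH_b\otimes R$. This gives the formula for $m_\lambda(b)$. If the order were infinite, analytic continuation would put the whole orbit of $\lambda$ in $F^0\Ec_b$, and $\lambda$ would be generic by Lemma \ref{L.bounded}.

Finally, let $f$ be a local section of $F^0\Ec$ with $f(b)=\lambda$. The flat section minus $f$ vanishes at $b$, and its derivative there is $-\nabla f\equiv-\theta_b(\lambda)$ modulo $F^0$.
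\end{proof}

\section{Heights at multiple points}\label{S.height}

\begin{theorem}\label{T.height}
There is a constant $c$ such that
\[
h(b)\le c\log(2\|\lambda\|)
\]
whenever $b\in B(\Qb)$ and $\lambda$ is a multiple exceptional endomorphism of $\A_b$.
\end{theorem}

\subsection{The kernel of the Higgs field}

Let $\Kc\subset\Ec^0$ be the subbundle on $\bar B$ which generically is the kernel of $\theta$. After removing finitely many points, we have $\Kc_b=\ker\theta_b$ for all $b\in B$. Over $\C$ we identify $\Ec^0_b$ with the space of vectors of type $(0,0)$ in $\EE_b\otimes\C$. The following lemma is known (compare \cite{Zu}); we include the short proof because the case of equality matters.

\begin{lemma}\label{L.neg}
Every subbundle $\Sc\subset\Kc$ on $\bar B_\C$ has $\deg\Sc\le0$. If $\deg\Sc=0$, then all vectors in $\Sc_b$, for $b\in B(\C)$, are bounded.
\end{lemma}
\begin{proof}
With respect to the Hodge decomposition, the flat connection is $\nabla_H+\theta+\theta^*$, where $\nabla_H$ is the Chern connection of the Hodge metric and $\theta^*$ is the adjoint of $\theta$. Let $s$ be a local generator of $\det\Sc$, let $(e_i)$ be a unitary frame of $\Sc$, and let $\alpha$ be the second fundamental form of $\Sc$ in $\Ec^0$. On $B$, Griffiths' curvature formula \cite[\S7]{Sc} gives
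\begin{equation}\label{E.curv}
\frac{\partial^2}{\partial z\,\partial\bar z}\log\|s\|^2=\sum_i\bigl(\|\theta^*e_i\|^2-\|\theta e_i\|^2+\|\alpha e_i\|^2\bigr).
\end{equation}
As $\theta e_i=0$, the function $\log\|s\|$ is subharmonic. Near a point of $\bar B\setminus B$ it is $O(\log\log1/|z|)$ by (L), so it extends subharmonically across that point. Hence $-\deg\Sc$ is the total mass of the positive measure $\frac{i}{2\pi}\partial\bar\partial\log\|s\|^2$ on $\bar B$.

If the mass is zero, then $\theta^*$ and $\alpha$ vanish on $\Sc$, by \eqref{E.curv}. So $\Sc$ is preserved by the flat connection, which coincides on it with $\nabla_H$. Thus the monodromy acts on $\Sc_b$ by isometries.
\end{proof}

\subsection{Proof of Theorem \ref{T.height}}

By the lemma, the subsheaf generated by two subbundles of $\Kc$ of degree $0$ is again a subbundle of degree $0$. So there is a largest one, $\Kc_0$ (possibly zero), and it is defined over $k$. Every nonzero subbundle of $\Nc=\Kc/\Kc_0$ has negative degree. By Hartshorne's criterion \cite[Theorem 2.4]{Ha}, a vector bundle on a complete curve in characteristic $0$ is ample when all its nonzero quotient bundles have positive degree. Hence $\Nc^\vee$ is ample, and $\Sym^n\Nc^\vee\otimes\Oc(-D)$ is generated by global sections for some $n\geq1$. We view a finite set of generators as maps
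\[
\varphi_1,\dots,\varphi_r:\Kc\longrightarrow\Oc(-D),
\]
homogeneous of degree $n$ on the fibres. Their common zero set is $\Kc_0$.

Let $\xi\in\Ec^0_b$ be the class of $\lambda$. By Lemma \ref{L.mult} we have $\xi\in\Kc_b$. Since $\lambda$ is exceptional, Lemmas \ref{L.bounded}(a) and \ref{L.neg} show that $\xi\notin\Kc_{0,b}$. So $\varphi_i(\xi)\ne0$ for some $i$.

Give $\Ec^0$ the norms $\|\cdot\|_v$ coming from the model $\mathfrak B$ at the finite places, and from continuous metrics on $\bar B$ at the infinite ones. Give $\Oc(-D)$ an adelic metric. Since $\bar B$ is complete, $\|\varphi_i(\xi)\|_v\le c_v\|\xi\|_v^n$, where $c_v$ depends only on the place of $k$ below $v$ and is $1$ for almost all of these. A nonzero vector $w$ in the fibre of $\Oc(-D)$ at $b$ satisfies $\sum_v\log\|w\|_v=h(b)+O(1)$. Therefore
\begin{equation}\label{E.prod}
h(b)\le n\sum_v\log\|\xi\|_v+O(1).
\end{equation}

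The two components of $\xi$ are the differential of $\lambda$ and the transpose of the differential of $\lambda^\dagger$. Over a number field of definition for $b$ and $\lambda$, the point $b$ extends to an integral point of $\mathfrak B$. The pull-back of $\mathfrak G$ to this point is semiabelian, so it is the identity component of the N\'eron model of $\A_b$. Both $\lambda$ and $\lambda^\dagger$ extend to it. Hence $\|\xi\|_v\le1$ at every finite place.

At an infinite place the Hodge norm of $\xi$ is $\|\lambda\|$. By (L) we get $\|\xi\|_v\le c\|\lambda\|(1+\ell_v(b))^c$, where $\ell_v\ge0$ is a local height for the divisor $\bar B\setminus B$. Since $\sum_v\ell_v(b)\ll1+h(b)$, the concavity of the logarithm gives
\[
\sum_v\log\|\xi\|_v\le\log\|\lambda\|+c\log(2+h(b)).
\]
Together with \eqref{E.prod}, this proves the theorem.\qed

\section{Finiteness of the multiple points}\label{S.finite}

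We state the main theorem for an arbitrary subvariation of $\EE$, as required by the applications.

\begin{theorem}\label{T.main}
Let $\A\to B$ be an abelian scheme over a smooth curve over $\Qb$, and let $\VV\subset\EE\otimes\Q$ be a subvariation of Hodge structure. For all but finitely many $b\in B(\Qb)$, if $\VV_b$ contains an exceptional endomorphism, then it contains one of multiplicity $1$. In particular, $m(b)=1$ for all but finitely many $b\in X_\A$.
\end{theorem}

\begin{corollary}\label{C.K3}
Let $\Xc\to B$ be a smooth projective family of K3 surfaces over a smooth irreducible curve over $\Qb$, and let $\rho$ be the Picard number of the geometric generic fibre. There is a finite set $\Sigma\subset B(\Qb)$ with the following properties for $b\in B(\Qb)\setminus\Sigma$.

{\rm(i)} If $\rho(\Xc_b)>\rho$, then some line bundle on $\Xc_b$ does not extend to the first-order neighbourhood of $b$.

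{\rm(ii)} If $\rho(\Xc_b)=\rho+1$, then a line bundle on $\Xc_b$ extends to first order only if a multiple of it comes from the geometric generic fibre. Thus $B$ meets the corresponding Noether--Lefschetz divisor transversally.
\end{corollary}
\begin{proof}
Let $\VV$ be the primitive part of the variation $H^2(\Xc_b,\Q(1))$. After a finite base change, the Kuga--Satake construction gives an abelian scheme $\A\to B$ over $\Qb$ and an embedding $\VV\subset\EE\otimes\Q$ of variations of Hodge structure (see \cite{An3}, \cite{MP}). Up to multiples, the primitive line bundles which do not come from the geometric generic fibre are the Hodge classes of $\VV_b$ with infinite monodromy orbit. These are the exceptional endomorphisms in $\VV_b$.

The obstruction to extending a line bundle to first order is the cup product of its class with the Kodaira--Spencer class, which is its image under $\theta_b$. So (i) follows from Theorem \ref{T.main} and Lemma \ref{L.mult}. The obstruction is additive and vanishes on the generic classes, whence (ii).
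\end{proof}

Theorem \ref{T.main} will be deduced from the following statement, in which $\lambda$ is an individual endomorphism.

\begin{theorem}\label{T.small}
Let $\kappa>0$. There are only finitely many $b\in B(\Qb)$ such that $\A_b$ has a multiple exceptional endomorphism $\lambda$ with
\begin{equation}\label{E.small}
\|\lambda\|\le\bigl(2d(b)(1+h(b))\bigr)^\kappa .
\end{equation}
\end{theorem}

\subsection{Preliminaries}\label{SS.tools}

We shall use the following results. `Definable' refers to the structure $\R_{\rm an,exp}$.

\medskip
\noindent{\bf(MW)} (Masser--W\"ustholz \cite[Theorem and \S6]{MW}; see also \cite{GR1}.) \emph{Let $A$ be a principally polarized abelian variety of dimension $g$ over a number field of degree $d$, with Faltings height $h_F(A)$. The discriminant of $\End(A_{\Qb})$ for the form $\Tr(\lambda\mu^\dagger)$ is at most $(2d\max\{1,h_F(A)\})^{\kappa(g)}$.}

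\medskip
\noindent{\bf(HP)} (Habegger--Pila \cite[Corollary 7.2]{HP2}.) \emph{Let $(Z_a)$ be a definable family of subsets of $\R^p\times\R^q$ and let $\varepsilon>0$. There is a constant $c$ with the following property. Suppose that $T\ge1$ and that the points $(x,y)\in Z_a$ with $x\in\Z^p$, $|x|\le T$, have more than $cT^\varepsilon$ distinct coordinates $y$. Then $Z_a$ contains a real analytic arc $s\mapsto(x(s),y(s))$ with $x(s)$ semialgebraic and $y(s)$ non-constant.}

\medskip

We also need the \emph{period torsor} of an admissible variation of mixed Hodge structure on a smooth variety (see \cite[\S\S1--2]{BT}). Consider the bundle of isomorphisms from a fixed fibre of the local system to the fibres of the de Rham bundle. Parallel transport defines a leaf in this bundle, and the period torsor $P$ is the Zariski closure of the leaf. It is a principal bundle under the Zariski closure of the monodromy group, and the horizontal vector fields are tangent to it. We write $p\cdot M$ for the image of a flat vector $M$ under $p\in P$.

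\subsection{Semialgebraic arcs}

Let $U\subset B(\C)$ be open and simply connected. We identify the fibres of $\EE$ over $U$ with a single lattice $E$, and put
\begin{equation}\label{E.Z}
Z_U=\{(M,z)\in E_\R\times U\ :\ M\text{ is not bounded},\ M\in F^0\Ec_z,\ \theta_z(M)=0\}.
\end{equation}

\begin{proposition}\label{P.arc}
The set $Z_U$ contains no real analytic arc $s\mapsto(M(s),z(s))$ with $M(s)$ semialgebraic and $z(s)$ non-constant.
\end{proposition}
\begin{proof}
Suppose that there is one. Fix a real parameter $s_0$, and extend the arc holomorphically to a small disc around $s_0$. Then $M(s)$ stays in an irreducible algebraic set $C\subset E_\C$ of dimension at most $1$.

Let $P$ be the period torsor of $\HH$ on $B$. It is smooth and irreducible, since $G$ is connected. Let $p(z)\in P$ be the point of the leaf above $z\in U$. Every open piece of the leaf is Zariski dense in $P$. Let $Y\subset P\times C$ be the Zariski closure of the curve $s\mapsto(p(z(s)),M(s))$. It is irreducible, and it dominates $P$ because $z(s)$ fills an open set. Moreover the algebraic conditions
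\begin{equation}\label{E.cond}
p\cdot M\in F^0\Ec,\qquad\theta(p\cdot M)=0
\end{equation}
hold on $Y$, because they hold for real $s$.

Put $M_0=M(s_0)$, $z_0=z(s_0)$ and $p_0=p(z_0)$. Let $Y_0\subset P$ be the fibre of $Y$ over $M_0$. It contains $p_0$, and
\begin{equation}\label{E.dim}
\dim_{p_0}Y_0\ge\dim Y-1\ge\dim P-1 .
\end{equation}
Let $\psi(p)$ be the class of $p\cdot M_0$ modulo $F^0\Ec$, regarded near $p_0$ as a vector of functions on $P$. Let $\delta$ be a horizontal vector field on $P$ with $\delta(p_0)\neq0$. As in Lemma \ref{L.mult}, at a zero of $\psi$ the derivative $\delta\psi$ is a multiple of $\theta(p\cdot M_0)$. So \eqref{E.cond} shows that $\psi$ and $\delta\psi$ both vanish on $Y_0$.

We claim that $d\psi(p_0)\ne0$. The group $G$ is normal in the generic Mumford--Tate group \cite[Theorem 1]{An1}. So its Lie algebra is a Hodge substructure of $\Ec_{z_0}$, say $\g=\g^{-1}\oplus\g^0\oplus\g^1$ with $\g^j$ of type $(j,-j)$. The derivative of $\psi$ in the vertical direction $x\in\g$ is the class of $[x,M_0]$. Suppose that all these classes vanish. The vector $M_0$ is real and lies in $F^0$, so it has type $(0,0)$. For $x\in\g^{-1}$, the bracket $[x,M_0]$ then has type $(-1,1)$ and lies in $F^0$, so it is zero. By the Poincar\'e--Birkhoff--Witt theorem for the enveloping algebra,
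\[
\mathcal U(\g)\cdot M_0=\mathcal U(\g^0\oplus\g^1)\,\mathcal U(\g^{-1})\cdot M_0=\mathcal U(\g^0\oplus\g^1)\cdot M_0\subset F^0\Ec_{z_0}.
\]
Thus $G\cdot M_0\subset F^0\Ec_{z_0}$, and $M_0$ is bounded by Lemma \ref{L.bounded}(b). This contradicts \eqref{E.Z} and proves the claim.

Choose a component $\psi_1$ of $\psi$ with $d\psi_1(p_0)\ne0$. Near $p_0$, the set $\{\psi_1=0\}$ is a smooth hypersurface containing $Y_0$. By \eqref{E.dim} it coincides with $Y_0$ near $p_0$. Since $\delta\psi_1$ vanishes on it, the field $\delta$ is tangent to it. Hence the proper algebraic subset $Y_0$ of $P$ contains an open piece of the leaf. This is impossible.
\end{proof}

\subsection{Proof of Theorems \ref{T.small} and \ref{T.main}}

\begin{proof}[Proof of Theorem \ref{T.small}]
Let $(b,\lambda)$ be as in the statement and put $d=d(b)$. Theorem \ref{T.height} and \eqref{E.small} give $h(b)\ll\log2d+\log(1+h(b))$. Hence
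\begin{equation}\label{E.poly}
h(b)\ll\log2d,\qquad\|\lambda\|\ll d^{2\kappa}.
\end{equation}
By Northcott's theorem it suffices to bound $d$.

Cover $B(\C)$ by finitely many open sets $U$, each of which is a small relatively compact disc or a sector at a point of $\bar B\setminus B$. The period matrix $\tau$ and its derivative are definable on $U$, by \eqref{E.tau} in the case of a sector. The last two conditions in \eqref{E.Z} are polynomial in $M$, $\tau(z)$ and $\tau'(z)$, and the first one removes a linear subspace. So each $Z_U$ is definable.

Conjugating $(b,\lambda)$ over $k$, we obtain $d$ distinct points $b'\in B(\C)$. Each of them carries a multiple exceptional endomorphism $\lambda'$ with $\|\lambda'\|=\|\lambda\|$. One of the sets $U$ contains $\gg d$ of these points. By Lemmas \ref{L.bounded}(a) and \ref{L.mult}, the corresponding pairs $(\lambda',b')$ lie in $Z_U$, and of course $\lambda'\in E$.

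If $U$ is a sector with parameter $z$, Liouville's inequality gives $\log(1/|z(b')|)\ll d(1+h(b))\ll d^2$. So, by (L) and \eqref{E.poly}, the coordinates of $\lambda'$ in a basis of $E$ are at most $T=c\,d^{c}$. The same bound is clear if $U$ is a disc. Apply (HP) with $\varepsilon$ so small that $T^\varepsilon\ll d^{1/2}$. If $d$ were large, $Z_U$ would contain an arc of the kind excluded by Proposition \ref{P.arc}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T.main}]
We have $h_F(\A_b)\ll1+h(b)$, and nonzero endomorphisms have norm at least $1$. So (MW) and Minkowski's second theorem show that $\End(\A_b)\otimes\Q$ is spanned by endomorphisms $\lambda_1,\dots,\lambda_r$ satisfying \eqref{E.small}, with $\kappa$ independent of $b$.

Let $e:\EE\otimes\Q\to\VV$ be the orthogonal projection. It is a morphism of variations of Hodge structure, and some fixed positive multiple $n_0e$ preserves $\EE$. The elements $n_0e(\lambda_i)$ are endomorphisms of $\A_b$, of norm at most $n_0\|\lambda_i\|$, and they span the Hodge classes of $\VV_b$. If $\VV_b$ contains an exceptional endomorphism, one of them is exceptional. By Theorem \ref{T.small}, with a larger $\kappa$, it has multiplicity $1$ unless $b$ lies in a fixed finite set.
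\end{proof}

\section{Sections tangent to a family of curves}\label{S.curve}

\subsection{Introduction}

Amoroso, Masser and Zannier \cite[\S2.3]{AMZ} ask whether the points of $B$ where the multiples of a section meet a given subvariety of an abelian scheme have bounded height. We do not answer this question. But at a point of tangency the derivative of the section is a tangent vector of small height, and for families of curves this leads to a bound for the height, and then to finiteness.

\begin{theorem}\label{T.curve}
Let $\A\to B$ be a non-isotrivial abelian scheme over a smooth irreducible curve over $\Qb$, whose geometric generic fibre is simple of dimension $g\ge2$. Let $V\subset\A$ be an irreducible closed surface over $\Qb$ which dominates $B$. There is a finite set $\Sigma\subset B$ such that, for every section $\gamma$ not contained in $V$, the scheme $\gamma^{-1}(V)$ is reduced outside $\Sigma$.
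\end{theorem}

\subsection{Preliminaries}

We make the reductions of Section \ref{S.Higgs}. Let $K=\Qb(B)$, let $A$ be the generic fibre of $\A$, and let $C\subset A$ be that of $V$. After a base change, the endomorphisms of $A$, the geometric components of $C$ and the singular points of $C$ are all defined over $K$. By the Lang--N\'eron theorem the group of sections $\Gamma=A(K)$ is finitely generated, and the canonical height over $K$ defines a Euclidean norm $|\gamma|$ on $\Gamma\otimes\R$. We take $k$ so large that $V$ and all the sections are defined over $k$. We write $\hat h$ for the N\'eron--Tate height on the fibres.

We shall use the following results.

\medskip
\noindent{\bf(S)} (Silverman \cite[Theorems A and B]{Si}, with bilinearity on $\Gamma$.) \emph{For a relatively ample line bundle $L$ and $y\in\A_t$, we have $\hat h(y)\ll|h_L(y)|+1+h(t)$. There is $h_0$ such that $\hat h(\gamma(t))\gg|\gamma|^2h(t)$ for all $\gamma\in\Gamma$ when $h(t)\ge h_0$.}

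\medskip
\noindent{\bf(GR)} (Gaudron--R\'emond \cite{GR2}, after Masser and David.) \emph{A non-torsion point of a principally polarized abelian variety $A'$ of dimension $g$, both defined over a number field of degree $d$, has height at least $(2d\max\{1,h_F(A')\})^{-\kappa(g)}$.}

\medskip
\noindent{\bf(BC)} (Barroero--Capuano \cite[Theorem 1.1]{BC}.) \emph{A curve over $\Qb$ in an abelian scheme over a curve, not contained in a proper subgroup scheme even after base change, meets the union of the flat subgroup schemes of codimension at least $2$ in a finite set.}

\medskip
\noindent{\bf(BT)} (Bakker--Tsimerman \cite[Theorem 1.1]{BT}.) \emph{Let $P$ be the period torsor of an admissible graded-polarizable variation of integral mixed Hodge structure on a smooth variety $Z$, with algebraic monodromy group $G_Z$. If an irreducible analytic curve in the leaf has Zariski dense projection to $Z$, then its Zariski closure in $P$ has dimension at least $\dim G_Z+1$.}

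\medskip

Apply (BC) to the curve in a fibred power of $\A$ given by a maximal $\End(A)$-independent set of sections. As $g\ge2$, any nontrivial linear relation defines a subgroup scheme of codimension at least $2$. So, after removing finitely many points, \emph{the specialization map $\Gamma\to\A_t$ is injective for every $t$.}

In particular, a section not contained in $V$ does not meet the sections given by the singular points of $C$. We may therefore treat the components of $C$ separately, and assume that $C$ is geometrically irreducible. We may also assume that the sections in question meet $V$ only in the locus $V^\circ$ where $V\to B$ is smooth. Since $A$ is simple, $C-C$ generates $A$. Shrinking $B$, we arrange that every $V_t$ is irreducible, that $V_t-V_t$ generates $\A_t$, and that $B$ has a nowhere vanishing vector field $\partial$.

Put $\gamma'(t)=d\gamma_t(\partial)$. Then $\gamma^{-1}(V)$ is non-reduced at $t$ exactly when $\gamma(t)\in V$ and $\gamma'(t)$ is tangent to $V$. We call such a pair $(\gamma,t)$ a \emph{tangency}. Each $\gamma$ has finitely many tangencies, so it suffices to bound $|\gamma|$.

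\subsection{Height and degree of a tangency}

Let $\PP(T\A)$ be the bundle of lines tangent to the total space $\A$. Let $Q\subset\PP(T\A)$ be the closure of the set of lines tangent to $V^\circ$.

\begin{lemma}\label{L.ample}
The dual tautological bundle $\Oc(1)$ is ample on the generic fibre of $Q\to B$.
\end{lemma}
\begin{proof}
Let $\nu:\tilde V\to V$ be the normalization, and $\tilde C$ its generic fibre. Let $\Fc$ be the restriction to $\tilde C$ of the image of $\nu^*\Omega_{\A}\to\Omega_{\tilde V}$, the differentials being taken over $\Qb$. The generic fibre of $Q$ is the image of the projective bundle of $\Fc$ under a finite map compatible with $\Oc(1)$. So it suffices to show that $\Fc$ is ample. There is an exact sequence
\[
0\to\Oc\to\Fc\to\Lc\to0,
\]
where $\Oc$ is the pull-back of $\Omega_B$ and $\Lc\subset\Omega_{\tilde C}$ is generated by the invariant forms of $A$. As $C-C$ generates $A$, we have $h^0(\Lc)\ge g\ge2$. Hence $\deg\Fc=\deg\Lc>0$.

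Let $\Lc'$ be a quotient line bundle of $\Fc$, over $\bar K$. If the map $\Oc\to\Lc'$ is zero, then $\Lc'=\Lc$. Otherwise $\deg\Lc'\ge0$, with equality only if this map is an isomorphism. In that case the pull-back to $\tilde C$ of
\[
0\to\pi^*\Omega_B\to\Omega_\A\to\Omega_{\A/B}\to0
\]
splits. The class of this sequence is the Kodaira--Spencer class in $H^1(A,\Oc)\otimes\Lie A$, and $H^1(A,\Oc)\to H^1(\tilde C,\Oc)$ is injective. So $\A$ would be isotrivial. Thus $\deg\Lc'>0$ in all cases, and Hartshorne's criterion applies.
\end{proof}

\begin{proposition}\label{P.tang}
For every tangency $(\gamma,t)$, outside finitely many fibres, we have
\begin{equation}\label{E.tang}
\hat h(\gamma(t))\ll(1+h(t))\log(2+|\gamma|).
\end{equation}
If $|\gamma|$ is large enough, then $h(t)<h_0$ and $|\gamma|\ll d(t)^\kappa$.
\end{proposition}
\begin{proof}
Embed $\A$ in $\PP^N\times B$ and put $L=\Oc_{\PP^N}(1)$. Define norms $\|\cdot\|_v$ on $T\A\subset T\PP^N\oplus\Oc\,\partial$ by the standard metrics of $\PP^N$ and by $\|\partial\|_v=1$. Let $|t|_v$ be the maximum of $1$ and of the absolute values of fixed affine coordinates of $t$. Let $\mu_v(t)$ denote any quantity of the form $\log c_v+c\log|t|_v$, where $c_v\geq1$, and $c_v=1$ above almost all primes. Then $\sum_v\mu_v(t)\ll1+h(t)$. By the Nullstellensatz, a fixed morphism of vector bundles on a projective $B$-scheme has norm at most $\exp\mu_v(t)$ above $t$.

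Applying this to the differential of the addition map, we get
\[
\log\|(\gamma_1+\gamma_2)'(t)\|_v\le\max_i\log\|\gamma_i'(t)\|_v+\mu_v(t).
\]
Fix a finite symmetric set of generators $\sigma$ of $\Gamma$. They satisfy $\log\|\sigma'(t)\|_v\le\mu_v(t)$. By binary expansion, $\gamma$ is obtained from them by $O(\log(2+|\gamma|))$ additions and doublings. Hence
\begin{equation}\label{E.jet}
\sum_v\log\|\gamma'(t)\|_v\ll(1+h(t))\log(2+|\gamma|).
\end{equation}

By Lemma \ref{L.ample}, after shrinking $B$, the bundle $\Oc(n)\otimes L^{-1}$ is generated on $Q$ by finitely many sections, for some $n\ge1$. For a tangency, one of them takes the vector $\gamma'(t)$ to a nonzero element of the fibre of $L^{-1}$ at $\gamma(t)$. As in \eqref{E.prod}, this gives
\[
h_L(\gamma(t))\le n\sum_v\log\|\gamma'(t)\|_v+O(1+h(t)).
\]
Now \eqref{E.tang} follows from \eqref{E.jet} and (S). Comparing it with the lower bound in (S), where we may take $h_0\geq1$, we see that $h(t)<h_0$ for large $|\gamma|$.

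For such $t$, consider the quadratic form $q_t(\eta)=\hat h(\eta(t))$ on $\Gamma\otimes\R$. Its eigenvalues with respect to $|\cdot|^2$ are bounded above, since the generators specialize to points of bounded height. Specialization is injective, so (GR) gives $q_t(\eta)\gg d(t)^{-\kappa}$ for every non-torsion $\eta\in\Gamma$. By Minkowski's theorem $\det q_t\gg d(t)^{-\kappa}$, with a new $\kappa$, and the least eigenvalue then satisfies the same bound. So \eqref{E.tang} yields $|\gamma|^2\ll d(t)^\kappa\log(2+|\gamma|)$.
\end{proof}

\subsection{Proof of Theorem \ref{T.curve}}

Over a disc $U\subset B(\C)$, a basis of $\HH$ defines the Betti map $\beta:\A|_U\to\R^{2g}/\Z^{2g}$, which gives the real coordinates of the logarithm. For $\gamma\in\Gamma$, define
\[
u:V^\circ\to\A,\qquad u(y)=\gamma(\pi(y))-y .
\]
We call $y\in V^\circ|_U$ \emph{critical} if the real differential of $\beta\circ u$ at $y$ is not injective. If $(\gamma,t)$ is a tangency, then $\gamma(t)$ is critical, since the vector $\gamma'(t)$ lies in the kernel.

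\begin{lemma}\label{L.arc2}
If $|\gamma|$ is large enough, there is no real analytic arc $s\mapsto(m(s),y(s))$ in $\R^{2g}\times V^\circ|_U$ such that $m(s)$ is semialgebraic, $y(s)$ is non-constant and critical, and $m(s)$ represents $\beta(u(y(s)))$.
\end{lemma}
\begin{proof}
Suppose that there is one. The $1$-motive $[\Z\to\A]$, $1\mapsto u$, defines on $V^\circ$ an admissible variation
\[
0\to\pi^*\HH\to\MM\to\Z\to0,\qquad\MM_y=\{(w,a)\in\Lie\A_{\pi(y)}\times\Z\ :\ \exp w=a\,u(y)\}.
\]
Let $\Mc$ be its de Rham bundle. Then $F^0\Mc$ is the kernel of $\Mc\to\Lie\A$. Let $\Mc_1\subset\Mc$ be the affine subbundle, of rank $2g$, lying over $1$. The Higgs field sends $\xi\in F^0\Mc_y$ to a linear map $\theta_y(\xi):T_yV\to\Lie\A_{\pi(y)}$.

Near the arc, choose a logarithm $w$ of $u$ such that $w(y(s))=m(s)$ under the identification $\Lie\A=\HH\otimes\R$. Then $M(s)=(w,1)-m(s)$ is a semialgebraic family of real flat sections of $\Mc_1$, and $M(s)\in F^0\Mc_{y(s)}$. For fixed $s$, the image of $M(s)$ in $\Lie\A$ is $\beta\circ u-m(s)$. As in Lemma \ref{L.mult}, its differential at $y(s)$ is $-\theta_{y(s)}(M(s))$. So this linear map is not injective.

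Let $Z$ be the smooth locus of the Zariski closure of the arc $y(s)$ in $V^\circ$. It is irreducible, of dimension $1$ or $2$, and we may shorten the arc so that it lies in $Z$. The points $(y(s),M(s))$ belong to the algebraic set
\[
\Delta=\{(y,\xi)\in\Mc_1|_Z\ :\ \xi\in F^0\Mc_y,\ \theta_y(\xi)\text{ is not injective}\}.
\]

\emph{We have $\dim\Delta\le g+1$.} The affine bundle $F^0\Mc\cap\Mc_1$ has rank $g$, so this is clear if $Z$ is a curve. If $Z=V^\circ$, we must show that $\Delta$ is not the whole of this bundle. Let $t=\pi(y)$. Up to sign, the restriction of $\theta_y(\xi)$ to $T_yV_t$ is the inclusion of this line in $\Lie\A_t$. Adding to $\xi$ an element $f\in F_t$ changes the value of $\theta_y(\xi)$ on a lift of $\partial$ by the image of $f$ under the Kodaira--Spencer map $F_t\to\Lie\A_t$. So if $\Delta$ were the whole bundle, the image of that map would lie in the line $T_yV_t$ for every $y\in V_t^\circ$. These lines span $\Lie\A_t$, and $g\ge2$. The Kodaira--Spencer map would thus vanish identically, which is false.

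\emph{The algebraic monodromy group $G_Z$ of $\MM|_Z$ contains all translations by $\HH\otimes\C$.} If $Z$ lies in a fibre $V_t$, the monodromy consists of the translations by the image of $H_1(Z,\Z)$ in $\HH_t$. This image has finite index, because $V_t-V_t$ generates $\A_t$. If $Z$ dominates $B$, then $\A$ remains simple and non-isotrivial over $Z$. By Andr\'e's theorem \cite[Theorem 3]{An1}, the assertion holds unless $u|_Z$ is a torsion section. In the latter case $Z$ is a curve, and it defines a point of $C(\bar K)$ which differs from $\gamma$ by a torsion point. But $C$ contains no coset of positive dimension, so it meets $\Gamma+A_{\rm tors}$ in a finite set, by the Mordell--Lang theorem \cite{Mc}. This case is therefore excluded for large $|\gamma|$.

Let $P$ be the period torsor of $\MM|_Z$, and let $p(s)$ be the point of the leaf above $y(s)$. For a fixed flat vector $M$ lying over $1$, the map $p\mapsto p\cdot M$ sends $P$ onto $\Mc_1|_Z$, with fibres of dimension $\dim G_Z-2g$. The vectors $M(s)$ lie in an algebraic set of dimension at most $1$, and $p(s)\cdot M(s)\in\Delta$. So the complexification of the arc $p(s)$ lies in an algebraic subset of $P$ of dimension at most
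\[
1+(g+1)+(\dim G_Z-2g)\le\dim G_Z .
\]
Its projection to $Z$ is Zariski dense. This contradicts (BT).
\end{proof}

We can now conclude. Let $(\gamma,t)$ be a tangency with $|\gamma|$ large. The $d(t)$ conjugates $t'$ of $t$ over $k$ give tangencies $(\gamma,t')$ with the same $\gamma$. By Proposition \ref{P.tang} the height of $t$ is bounded, so at least half of these conjugates lie in a fixed compact subset of $B(\C)$. Cover this set by finitely many small relatively compact discs $U$. One of them contains $\gg d(t)\gg|\gamma|^{1/\kappa}$ conjugates.

On $U$, choose real analytic lifts to $\R^{2g}$ of $\beta\circ\sigma$, for $\sigma$ in a set of generators of $\Gamma$. Taking linear combinations, we get a lift $\beta_\gamma$ of $\beta\circ\gamma$ of size $\ll|\gamma|$. Let $\tilde\beta(y)\in[0,1)^{2g}$ represent $\beta(y)$. The sets
\[
Z_\gamma=\{(m,y)\in\R^{2g}\times V^\circ|_U\ :\ m=\beta_\gamma(\pi(y))-\tilde\beta(y),\ y\text{ is critical}\}
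\]
belong to a single definable family, parametrized by the coefficients of $\gamma$, regarded as real numbers. Each conjugate $t'\in U$ gives a point $(m,\gamma(t'))\in Z_\gamma$ with $m\in\Z^{2g}$ and $|m|\ll|\gamma|$. For large $|\gamma|$, (HP) with $\varepsilon=1/(2\kappa)$ produces an arc of the kind excluded by Lemma \ref{L.arc2}. Hence $|\gamma|$ is bounded, and the theorem follows.\qed

\section{Examples}

\begin{example}
Let $f_1,f_2$ be non-constant rational functions on $B$ such that no modular polynomial $\Phi_N(f_1,f_2)$ vanishes identically. Then \emph{outside a finite set independent of $N$, all the zeros of $\Phi_N(f_1,f_2)$ are simple.}

Indeed, after a base change let $\A=E_1\times E_2$, where $E_i$ has invariant $f_i$, and let $\VV$ be the variation of homomorphisms from the first factor to the second. Discard the points where some $f_i$ is $0$, $1728$ or $\infty$. Discard also those where both curves have complex multiplication, which are finite in number by Andr\'e's theorem \cite{An2}. At a remaining zero $b$ of $\Phi_N(f_1,f_2)$, the group $\Hom(E_{1,b},E_{2,b})$ is generated by one isogeny $\lambda$. So exactly one factor of the product $\Phi_N(j(\tau_1),j(\tau_2))=\pm\prod_M(j(M\tau_1)-j(\tau_2))$ vanishes at $b$. Its order is $m_\lambda(b)$, by Lemma \ref{L.mult}, and Theorem \ref{T.main} applies. This case belongs to the modular setting mentioned in the introduction, and we do not claim priority for it.
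\end{example}

\begin{example}
Let $\A\to B$ be a family of principally polarized abelian surfaces whose geometric generic fibre has Picard number $1$. Take for $\VV$ the endomorphisms of trace zero fixed by $\dagger$. We find that \emph{at all but finitely many fibres of Picard number $2$, the curve $B$ is transversal to the Humbert surface through the point.} These fibres include the simple surfaces with real multiplication only, and the products, up to isogeny, of two non-isogenous elliptic curves.
\end{example}

\begin{example}
Let $H_t$ be the curve $y^2=x^6+x+t$, embedded in its Jacobian by means of one of its points at infinity $\infty_\pm$, and let $\sigma$ be the class of $\infty_+-\infty_-$. This is the example singled out in \cite[\S2.3]{AMZ}. The family of Jacobians is simple and non-isotrivial \cite{MZ}. For each $n$ such that $n\sigma$ is not contained in the family of curves, the condition $n\sigma(t)\in H_t$ is a polynomial equation in $t$. Theorem \ref{T.curve} shows that \emph{outside one finite set, the roots of all these equations are simple.}
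\end{example}

\end{document}
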